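\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\proof}{\emph{Proof.~}}
\def\qed{\hfill$\Box$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\SL}{\mathrm{SL}}

\title{Superrigidity of non-archimedean lattices\\ in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a simple algebraic group of rank $r\geq 2$ over a non-archimedean local field. We prove that every isometric action of $\Gamma$ on a complete CAT(0)-space of dimension at most $r$ fixes a point or preserves a convex, rescaled copy of the Bruhat-Tits building. The bound on the dimension is sharp.

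The result extends to irreducible lattices in products, and to spaces of arbitrary dimension whose flats branch in a suitable way.
\end{abstract}

\section{Introduction}

The problem of geometric superrigidity asks whether a lattice of higher rank can act on a nonpositively curved space in any way other than the obvious ones. For a lattice in a simple group over a non-archimedean local field, the expected answer is that an action without fixed points, in the space or at infinity, contains the action on the Bruhat-Tits building; see \cite{Pan} for a discussion.

Three methods have been used. The algebraic method of Margulis \cite{Mar} applies when the target is itself associated with an algebraic group. The method of harmonic maps, introduced for singular targets in \cite{GS}, was adapted to non-archimedean lattices in \cite{Wan,IN,Pan}. It requires a spectral inequality between the links of the building and the tangent cones of the target, and hence information on these cones. The third method recognizes the building from its boundary. The theorems of Leeb \cite{Lee} and Caprace-Monod \cite{CM} do this for locally compact spaces in which geodesics can be extended. In rank one the last assumption cannot be dropped \cite{MP}.

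A related line of work asks how small a space with a fixed point free action can be. Farb \cite{Far} showed that $\SL_n(\Z[1/p])$, $n\geq3$, fixes a point in every CAT(0)-complex of dimension less than $n-1$, which is the dimension of its building. After progress in \cite{FL}, the corresponding statement below the rank was recently obtained for all lattices in simple real and $p$-adic groups of higher rank by Bader, Bader, Bader and Sauer \cite{BBBS}. So for a $p$-adic lattice the rank is the first dimension in which the superrigidity problem has any content. The results just quoted do not say which actions occur there.

We settle the problem in this critical dimension. The space is only assumed to be complete, and nothing is assumed about the action. In particular the building is the only example which shows that Farb's bound is attained, in the sense that every other example contains it.

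Our approach comes from the work of M\"uhlherr, Struyve and Van Maldeghem \cite{MSV} on Galois descent. They find an affine building inside a thickened version of it, by selecting one flat for each apartment at infinity. The obstruction to gluing these flats is a \emph{triangle configuration}: three flats which pairwise share a half-flat but have no common point. If a certain \emph{minimal angle} exceeds $\pi/3$, the angle sum in a CAT(0)-triangle rules this out. In our situation neither an ambient building nor an embedded building at infinity is given. We obtain flats for almost all apartments from an ergodic theorem, and we synchronize them using the ergodicity of singular tori, as in the work of Margulis. In the critical dimension the minimal angle is $\pi$, and the argument of \cite{MSV} then yields the building.

The proof also works in higher dimensions, as long as flats which share a hemisphere at infinity actually meet. For most root systems, including that of $\SL_n$, a commutator argument then removes the bound $\pi/3$ altogether. We do not solve the problem for arbitrary targets of dimension greater than the rank; see Remark~\ref{rem:open}.

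\section{Preliminaries}

Apart from Subsection~\ref{s:angle}, this section collects known material. Our general reference is \cite{BH}.

\subsection{CAT(0)-spaces and their dimension}\label{s:cat}

Let $X$ be a complete CAT(0)-space. Its \emph{dimension} is the supremum of the covering dimensions of its compact subsets \cite{Kle}. One has $\dim(\R\times X)=\dim X+1$, and $X$ is an $\R$-tree if $\dim X\leq1$. An upper bound on the dimension passes to ultralimits \cite[Lem.~11.1]{Lyt}. The \emph{telescopic dimension} of $X$ is the supremum of the dimensions of its asymptotic cones \cite{CL}. It is at most $\dim X$.

The boundary $\partial X$ carries the angular metric $\angle$. The Euclidean cone $C(X)$ over it is a complete CAT(0)-space which embeds isometrically in an asymptotic cone of $X$. Let $b_\xi$ be a Busemann function at $\xi\in\partial X$. Its derivative at $x$ in the direction of $\eta\in\partial X$ is $-\cos\angle_x(\xi,\eta)$, and its asymptotic slope along a ray to $\eta$ is $-\cos\angle(\xi,\eta)$.

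The projection $\pi_C$ onto a closed convex set $C$ is $1$-Lipschitz and commutes with every isometry $u$ stabilizing $C$. We will use two consequences.
\begin{itemize}
\item[(P1)] The map $\pi_C$ does not increase the displacement of $u$.
\item[(P2)] If $u$ has a fixed point, then $\pi_{\Fix(u)}$ maps $C$ into $C$.
\end{itemize}

\subsection{The minimal angle of a CAT(0)-space}\label{s:angle}

Let $r\geq2$. An \emph{$r$-flat} is a subset isometric to $\R^r$. Two $r$-flats are \emph{adjacent} if their boundaries share a closed hemisphere. They then lie in the parallel set $\R^{r-1}\times T$ determined by the equator, where they correspond to two lines of $T$ with a common end. So if they are distinct and meet, they intersect in a half-flat bounded at infinity by that hemisphere. In this case their \emph{angle} is the angle between the two outward normal rays at a boundary point of the half-flat.

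We say that \emph{the $r$-flats of $X$ branch} if any two adjacent $r$-flats meet. An $r$-flat is then determined by its boundary. The \emph{minimal angle} of $X$ is the infimum of the angles between distinct adjacent $r$-flats, or $\pi$ if there are none.

\begin{lemma}\label{lem:pi}
If $\dim X\leq r$, then the $r$-flats of $X$ branch and the minimal angle is $\pi$.
\end{lemma}
\proof The space $T$ above is an $\R$-tree. \qed

\subsection{Simple groups over local fields}\label{s:groups}

Let $H$ be the group of $k$-points of a connected, simply connected, absolutely almost simple group over a local field $k$, of $k$-rank at least two. Fix a maximal split torus, and let $Z$ and $N$ be the groups of $k$-points of its centralizer and normalizer. Let $\A$ be the corresponding apartment of the Bruhat-Tits building, or flat of the symmetric space. We choose an origin and identify $\A$ with its vector space $V$ of translations.

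There is an action $\nu$ of $N$ on $\A$ in which $Z$ acts by translations. The linear part $\bar n$ of $\nu(n)$ belongs to the Weyl group $W=N/Z$, which is irreducible on $V$. Evaluating the cocharacters of the torus at a fixed element of $k^\times$ of absolute value less than one gives a free abelian group $A$. It is central and cocompact in $Z$ and normal in $N$, and $\nu$ identifies it with a lattice in $V$. By the Cartan decomposition, $H=CAC$ for some compact set $C$.

We regard a non-divisible root $\alpha$ as a linear form on $V$. Its root group $U_\alpha$ is such that $a^{-n}ua^n$ stays bounded for $n\geq 0$ if $u\in U_\alpha$ and $\alpha(\nu(a))\geq0$, and tends to $1$ if $\alpha(\nu(a))>0$. The group
\[A_\alpha=\{a\in A:\alpha(\nu(a))=0\}\]
centralizes $U_\alpha$. It is nontrivial because the rank is at least two. For $u\in U_\alpha\setminus\{1\}$ there are $u',u''\in U_{-\alpha}\setminus\{1\}$ such that $m(u)=u'uu''$ lies in $N$ and acts as the reflection in a hyperplane $M(u)$ parallel to $\ker\alpha$.

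Now let $k$ be non-archimedean. The following facts are in \cite[\S\S6.2, 7.1, 7.4]{BT}. Write $M(u)=\{x:\alpha(x)+\omega(u)=0\}$, put $\omega(1)=\infty$, and let
\[U_{\alpha,x,\rho}=\{u\in U_\alpha:\alpha(x)+\omega(u)\geq\rho\}.\]
\begin{itemize}
\item[(B1)] The stabilizer $H_x$ of $x\in\A$ is open. It is generated by the stabilizer of $x$ in $N$ and the groups $U_{\alpha,x,0}$. The building is the quotient of $H\times\A$ in which $(g,x)$ and $(h,y)$ are identified if $y=\nu(n)x$ and $g^{-1}hn\in H_x$ for some $n\in N$.
\item[(B2)] Suppose the root system is reduced and $\alpha,\beta$ are not proportional. Then $[U_{\alpha,x,\rho},U_{\beta,x,\rho'}]$ lies in the group generated by the $U_{p\alpha+q\beta,\,x,\,p\rho+q\rho'}$ with $p,q\geq1$.
\end{itemize}

\subsection{Lattices}\label{s:lattices}

Throughout, $G=G_1\times\dots\times G_s$, where $s\geq1$ and $G_i$ is a group as above over a local field $k_i$, of rank $r_i\geq2$. We put $r=\min r_i$. We let $\Gamma$ be an irreducible lattice in $G$, and we normalize Haar measure so that $\Omega=\Gamma\backslash G$ has volume one. Write $A_i,V_i$ for the objects $A,V$ of the factor $G_i$. We need three facts.
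\begin{itemize}
\item[(L1)] The groups $G_i$ and $\Gamma$ have property (T); see \cite{BHV}.
\item[(L2)] Every nontrivial element of $\prod A_i$ acts ergodically on $\Omega$; see \cite[Ch.~II]{Mar}.
\item[(L3)] The inclusion of $\Gamma$ in $G$ is a quasi-isometric embedding for the word metrics \cite{LMR}.
\end{itemize}

\subsection{Three theorems on groups and convex sets}

\begin{theorem}[\cite{CL}, Thm.~1.1]\label{thm:CL}
Let $X$ be a complete CAT(0)-space of finite telescopic dimension. If a nested family of nonempty closed convex subsets has empty intersection, then the intersection of their boundaries is nonempty and has intrinsic radius at most $\pi/2$.
\end{theorem}

\begin{theorem}[\cite{Ize}, Thm.~A]\label{thm:Iz}
Let a countable group act on a complete CAT(0)-space $X$ of finite telescopic dimension, without fixing a point of $\partial X$. Let $\mu$ be a symmetric generating probability measure with finite second moment in $X$. If the $\mu$-random walk has zero drift in $X$, then the group stabilizes a flat, possibly a point.
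\end{theorem}

\begin{theorem}[\cite{KM}]\label{thm:KM}
Let $w_n$ be an integrable cocycle of isometries of a complete CAT(0)-space over an ergodic probability preserving transformation, with drift $\ell>0$. Then almost surely there is a unique ray $c$ from $x_0$ with $d(w_nx_0,c(n\ell))=o(n)$.
\end{theorem}

\section{Statement of the main result}

\textbf{Main Result.} \emph{Let $\Gamma$ and $r$ be as in Subsection~\ref{s:lattices}, and let $\Gamma$ act by isometries on a complete CAT(0)-space $X$. Suppose that one of the following holds.
\begin{itemize}
\item[{\rm(a)}] The dimension of $X$ is at most $r$.
\item[{\rm(b)}] The telescopic dimension of $X$ is at most $r$, its $r$-flats branch, and $\Gamma$ fixes no point of $\partial X$. Moreover, the minimal angle of $X$ is strictly greater than $\pi/3$, or no $G_i$ has a relative root system of type $\mathsf{B}_n$, $\mathsf{C}_n$ or $\mathsf{BC}_n$.
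\end{itemize}
If $\Gamma$ fixes no point of $X$, then for some $i$ the field $k_i$ is non-archimedean, $r_i=r$, and there is a $\Gamma$-equivariant homothetic embedding of the Bruhat-Tits building of $G_i$ in $X$. The index $i$ and the image of the embedding are unique.}

The image is automatically closed and convex. Section~\ref{s:examples} shows that the bound in (a) is sharp and gives spaces satisfying the geometric conditions in (b).

\section{Flats with a prescribed boundary}

The following lemma is a version of an observation of Leeb \cite{Lee} for spaces which need not be locally compact.

\begin{lemma}\label{lem:flat}
Let $X$ be a complete CAT(0)-space of telescopic dimension at most $r$. Let $V$ be Euclidean of dimension $r$, and let $c:V\to C(X)$ be a positively homogeneous isometric embedding. Put
\[f=\int_{|v|=1}b_{c(v)}\,dv.\]
Then $f$ attains its minimum, and every minimum point lies on an $r$-flat with boundary $\{c(v):|v|=1\}$.
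\end{lemma}
\proof
The function $f$ is convex and Lipschitz. All its nonempty sublevel sets have the same boundary, namely the set of $\eta$ with $\int\cos\angle(\eta,c(v))\,dv\geq0$. This set contains the sphere $\{c(v):|v|=1\}$.

Suppose there is no minimum. By Theorem~\ref{thm:CL} there are $\eta_j\in\partial X$ with $\angle(\eta_j,c(v))\leq\pi/2+1/j$ for all unit vectors $v$. Replacing $v$ by $-v$ shows that these angles tend to $\pi/2$. So an ultrapower of $C(X)$ contains a point $p$ with $d(p,c(v))^2=1+|v|^2$ for all $v\in V$. Every triangle $p,c(v),c(w)$ is then flat \cite[II.2.9, II.2.10]{BH}. Hence the segments from $p$ to $c(V)$ form a Euclidean convex set of dimension $r+1$. This is impossible, since the ultrapower has dimension at most $r$.

Let $x$ be a minimum point and $w$ a unit vector. Differentiating $f$ towards $c(w)$ gives
\[0\geq\int\cos\angle_x(c(v),c(w))\,dv\geq\int\cos\angle(c(v),c(w))\,dv=0.\]
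By continuity, $\angle_x(c(v),c(w))=\angle(v,w)$ for all unit vectors $v,w$. So the rays from $x$ to the points $c(v)$ pairwise span flat sectors \cite[II.9.9]{BH}, and their union is a flat. \qed

If the $r$-flats of $X$ branch, this flat is unique. It is then exactly the set of minima of $f$, because $f$ is constant on it.

\section{Proof of the main result}

We first treat case (b), and deduce (a) in Subsection~\ref{s:casea}. Until then we assume that $\Gamma$ fixes no point of $X\cup\partial X$. Lemmas~\ref{lem:int} to~\ref{lem:sphere} use no other hypothesis, except that the telescopic dimension is finite. Passing to the closed convex hull of an orbit, we may assume that $X$ is separable.

A \emph{section} is a Borel map $\varphi:G\to X$ with $\varphi(\gamma g)=\gamma\varphi(g)$ for $\gamma\in\Gamma$. We identify sections which agree almost everywhere, and $G$ acts on them by $(h\varphi)(g)=\varphi(gh)$. An identity involving $g$ and further elements of $G$ is asserted for each choice of those elements and almost every $g$.

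The distance between two sections is a finite function on $\Omega$. By invariance of the measure, for any $a\in G$,
\begin{equation}\label{eq:close}
d(\varphi(ga^n),\varphi'(ga^n))/n\to0\quad\text{in measure.}
\end{equation}

\subsection{Spheres at infinity}

Let $S\ni1$ be a finite generating set of $\Gamma$. Let $U$ be a relatively compact open neighborhood of $1$ in $G$ whose translates $\gamma U$ are disjoint. Choose a continuous, symmetric probability density $p$ on $G$ whose support $B$ is compact and generates $G$, and with $p\geq\kappa>0$ on $U^{-1}SU$. Let $|\cdot|$ be the word length with respect to $B$, and let $P$ be right convolution with $p$ on $L^2(\Omega)$. By (L1) the norm $\lambda$ of $P$ on the functions of mean zero is less than one \cite[App.~G]{BHV}.

The next lemma is known in stronger forms (see \cite{Sha}); we include the short proof.

\begin{lemma}\label{lem:int}
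There is a section $\varphi$, equal to a constant $x_0$ on $U$, such that
\[\psi(h):=\int_\Omega d(\varphi(g),\varphi(gh))\,dg\leq\mathrm{const}\cdot(|h|+1).\]
\end{lemma}
\proof
The function $P^n1_U$ vanishes on the complement $E_n$ of the image of $UB^n$ in $\Omega$. Taking the inner product with $1_{E_n}$ gives $\mathrm{vol}(E_n)\leq\lambda^{2n}/\mathrm{vol}(U)$. Choose a Borel fundamental domain $D\supset U$ whose elements have minimal length in their $\Gamma$-orbits, up to an additive constant. Then $|\cdot|$ is integrable on $D$. Put $\varphi=\gamma x_0$ on $\gamma D$. By (L3) we have $d(x_0,\varphi(g))\leq\mathrm{const}\cdot(|g|+1)$ for all $g$, and the claim follows. \qed

The function $\psi$ is symmetric and subadditive. So $\ell(h)=\lim\psi(h^n)/n$ exists and is invariant under conjugation.

\begin{lemma}\label{lem:drift}
The function $\ell$ does not vanish identically on $\prod A_i$.
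\end{lemma}
\proof
Suppose it does. Subadditivity and the Cartan decomposition give $\psi(h)=o(|h|)$. Let $g_0$ be uniform in $U$, and let $g_n=g_0h_1\cdots h_n$, with independent $h_j$ of density $p$. Kingman's theorem, applied to the stationary walk on $\Omega$, gives $d(x_0,\varphi(g_n))=o(n)$ almost surely.

We extract a random walk on $\Gamma$, in the spirit of the discretization in \cite{BL}. If a step from $g$ to $g'$ has both endpoints in one translate $\gamma U$, mark it with probability $\kappa/p(g^{-1}g')$. Let $\tau_j$ be the time at which the $j$-th marked step ends, say in $\gamma_jU$, and put $\tau_0=0$, $\gamma_0=1$. The endpoint of a marked step is uniform in its translate, independently of the past. So the pairs $(\gamma_{j-1}^{-1}\gamma_j,\tau_j-\tau_{j-1})$ are independent and identically distributed.

Unmarked steps have the nonnegative, symmetric, $\Gamma$-invariant kernel
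\[p(g^{-1}g')-\kappa\sum_\gamma1_{\gamma U}(g)1_{\gamma U}(g').\]
Let $\tilde Q$ and $Q$ be the operators it defines on $L^2(G)$ and $L^2(\Omega)$. The law of $\gamma_1$ is $\mu(\gamma)=\kappa\sum_{n\geq0}\langle\tilde Q^n1_{\gamma U},1_U\rangle$. This is symmetric, and positive on $S$.

The norm of $Q$ is the supremum of $\langle Pf,f\rangle-\kappa(\int_Uf)^2$ over unit vectors $f\geq0$. If the first term is close to $1$, then $f$ is close to the constant $1$, so the second term is bounded away from zero. Hence $\|Q\|<1$. The probability that $\tau_1>n$ is $\langle Q^n1,1_U\rangle/\mathrm{vol}(U)$, so it decays exponentially. Since $|\gamma_1|\leq\tau_1+\mathrm{const}$, (L3) shows that $\mu$ has finite second moment.

Finally $\gamma_jx_0=\varphi(g_{\tau_j})$ and $\tau_j=O(j)$, so $\mu$ has zero drift. By Theorem~\ref{thm:Iz}, $\Gamma$ stabilizes a flat. By (L1) it fixes a point of that flat, a contradiction. \qed

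\begin{lemma}\label{lem:sphere}
There is a nonempty set $I$ of indices with the following property. After rescaling the $V_i$, for almost every $g$ there is a positively homogeneous isometric embedding $c_g:\bigoplus_{i\in I}V_i\to C(X)$ such that $c_g(\nu(a))$ is the velocity of $n\mapsto\varphi(ga^n)$, for $a\in\prod_{i\in I}A_i$. Moreover $\ell=0$ on $A_i$ for $i\notin I$. In particular the telescopic dimension of $X$ is at least $\sum_{i\in I}r_i$.
\end{lemma}
\proof
Let $a\in\prod A_i$. By (L2) and Theorem~\ref{thm:KM}, the sequence $\varphi(ga^n)$ follows a ray with speed $\ell(a)$, up to a sublinear error. Its \emph{velocity} $c_g(a)$ is the corresponding point of $C(X)$ of norm $\ell(a)$; it is the vertex if $\ell(a)=0$. For two elements $a,b$ we have
\[d(c_g(a),c_g(b))=\lim d(\varphi(ga^n),\varphi(gb^n))/n=\ell(a^{-1}b).\]
Indeed, the $n$-th term has the same distribution as $d(\varphi(g),\varphi(g(a^{-1}b)^n))/n$.

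So $\ell$ extends to a seminorm on $\bigoplus V_i$, and $c_g$ extends by homogeneity and continuity to an isometric embedding of the associated normed space. This space is then CAT(0), hence Euclidean. As $\ell$ is invariant under the Weyl groups, $\ell^2$ is a sum of multiples of the squared norms of the $V_i$. Let $I$ consist of the indices with nonzero coefficient. It is nonempty by Lemma~\ref{lem:drift}. \qed

From now on we assume (b). Then $I$ has a single element, say $I=\{1\}$, and $r_1=r$. We use the notation of Subsection~\ref{s:groups} for $G_1$, and we put $G'=\prod_{i>1}G_i$. Clearly $c_{\gamma g}=\gamma c_g$ for $\gamma\in\Gamma$. Moreover
\begin{equation}\label{eq:rules}
c_{gh}=c_g\ \ (h\in G'),\qquad c_{gn}=c_g\circ\bar n\ \ (n\in N),\qquad c_{gu}=c_g\text{ on }\{\alpha\geq0\}\ \ (u\in U_\alpha).
\end{equation}
To see this, note that the mean distance between $\varphi(gha^j)$ and $\varphi(gb^j)$ is $\psi(b^{-j}ha^j)$. It is bounded if $h\in N\times G'$ and $b=hah^{-1}$. It is also bounded if $h\in U_\alpha$, $b=a$ and $\alpha(\nu(a))\geq0$.

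\subsection{Flats and their charts}

Let $F(g)$ be the flat given by Lemma~\ref{lem:flat} for $c_g$. It is the set of minima of the corresponding function $f_g$. Hence $F(\gamma g)=\gamma F(g)$, and $F(gh)=F(g)$ for $h\in N\times G'$.

\begin{lemma}\label{lem:distinct}
For $u\in U_\alpha\setminus\{1\}$, the flats $F(g)$ and $F(gu)$ are adjacent and distinct.
\end{lemma}
\proof
They are adjacent by \eqref{eq:rules}. Let $v\perp\ker\alpha$ with $\alpha(v)>0$, and write $u=u_1mu_2$ with $m=m(u)$ and $u_1,u_2\in U_{-\alpha}$. By \eqref{eq:rules},
\[c_{gu}(-v)=c_{gu_1m}(-v)=c_{gu_1}(v),\qquad c_g(-v)=c_{gu_1}(-v).\]
So $c_g\neq c_{gu}$. If the flats were equal, these would be linear isometries onto the same space which agree on a half-space, and that is impossible. \qed

Thus $F(g)\cap F(gu)$ is a half-flat. We call its boundary the \emph{wall} $\mathcal W(g,u)$.

A \emph{system of charts} is a measurable, $\Gamma$-equivariant family of isometries $j_g:\A\to F(g)$ which induce $c_g$ at infinity. Such systems exist: one can let $j_g(0)$ be the projection of $\varphi(g)$ onto $F(g)$. This is measurable, being the limit as $\varepsilon\to0$ of the minimum points of $f_g+\varepsilon d(\varphi(g),\cdot)^2$. Any two systems differ by translations depending on $g\in\Omega$. For $x\in\A$ we write $J(x)$ for the section $g\mapsto j_g(x)$.

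The next lemma takes the place of the choice of middle flats in \cite{MSV}.

\begin{lemma}\label{lem:charts}
There is a system of charts with the following properties.
\begin{itemize}
\item[{\rm(i)}] We have $j_{gn}=j_g\circ\nu(n)$ for $n\in N$, and $j_{gh}=j_g$ for $h\in G'$.
\item[{\rm(ii)}] For each $u\in U_\alpha\setminus\{1\}$ there is a half-space $D(u)=\{\alpha\geq t(u)\}$ of $\A$, not depending on $g$, such that $F(g)\cap F(gu)=j_g(D(u))$ and $j_{gu}=j_g$ on $D(u)$.
\end{itemize}
\end{lemma}
\proof
Given a system of charts, let $t(g,u)$ be the value of $\alpha$ on $j_g^{-1}\mathcal W(g,u)$. For $u,\tilde u\in U_\alpha\setminus\{1\}$, the difference $t(g,u)-t(g,\tilde u)$ does not depend on the charts. It is a function on $\Omega$. It is invariant under $A_\alpha$, because $F(gau)=F(gua)=F(gu)$ for $a\in A_\alpha$. By (L2) it is constant.

Choose $u_\alpha\in U_\alpha\setminus\{1\}$ for each simple root $\alpha$. There is a unique system of charts with $t(g,u_\alpha)=0$ for all simple $\alpha$.

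For $h\in Z\times G'$, write $j_{gh}(x)=j_g(x+\tau(g,h))$. Since $\mathcal W(gh,u_\alpha)=\mathcal W(g,hu_\alpha h^{-1})$, we get $\alpha(\tau(g,h))=t(g,hu_\alpha h^{-1})$, which is constant in $g$. So $\tau$ is a homomorphism $Z\times G'\to V$. It is measurable by Fubini's theorem, hence continuous, and it is trivial on $G'$ by (L1). For $a\in A$ we have $j_{ga^n}(0)=j_g(n\tau(a))$, so \eqref{eq:close} gives $\tau(a)=\nu(a)$. As $Z/A$ is compact, $\tau=\nu$ on $Z$.

For $n\in N$ we have $j_{gn}=j_g\circ\nu'(g,n)$, where $\nu'(g,n)$ is an isometry with linear part $\bar n$. Computing $j_{gan}=j_{gn(n^{-1}an)}$ in two ways gives $\nu'(ga,n)=\nu'(g,n)$ for $a\in A$. So $\nu'$ does not depend on $g$, and it is an action of $N$ on $\A$. It has the same linear part as $\nu$, and agrees with $\nu$ on $Z$. The difference is a cocycle of the finite group $W$ with values in $V$, hence a coboundary. After translating all charts by one fixed vector, we have $\nu'=\nu$. This proves (i).

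By (i), the function $t(g,u)$ is now itself $A_\alpha$-invariant, so it is a constant $t(u)$. On $D(u)$ the map $j_{gu}^{-1}\circ j_g$ is a translation. It is $A_\alpha$-invariant too, so it is given by a constant vector $\sigma(u)$. Then $\sigma:U_\alpha\to V$ is a measurable, hence continuous, homomorphism. By (i) it is invariant under conjugation by $A$. Since a suitable element of $A$ contracts $U_\alpha$, we get $\sigma=0$. This proves (ii). \qed

We fix these charts. An element $u\in U_\alpha\setminus\{1\}$ fixes the section $J(x)$ if and only if $x\in D(u)$.

\begin{lemma}\label{lem:open}
The stabilizer of $J(x)$ in $U_\alpha$ is open, and $k_1$ is non-archimedean.
\end{lemma}
\proof
Translation is continuous in measure, so the stabilizer of a section is closed. These stabilizers increase with $\alpha(x)$ and exhaust $U_\alpha$. By Baire's theorem one of them is open. Conjugating by $A$ and using monotonicity, we see that all of them are open. If $k_1$ were archimedean, the connected group $U_\alpha$ would fix every $J(x)$, contrary to Lemma~\ref{lem:distinct}. \qed

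Define the \emph{defect} $e(u)$ of $u\in U_\alpha\setminus\{1\}$ by
\[D(u)=\{x:\alpha(x)+\omega(u)\geq e(u)\}.\]
It compares the wall at which the flats branch in $X$ with the wall $M(u)$ at which the apartments branch in the building. By Lemma~\ref{lem:charts}(i) it is invariant under conjugation by $N$. Our aim is to prove that it vanishes.

\subsection{Triangle configurations}

The following is the argument used in \cite{MSV} for their Condition (A5).

\begin{lemma}\label{lem:triangle}
We have $e(u)\geq0$. If the minimal angle of $X$ is strictly greater than $\pi/3$, then $e(u)=0$.
\end{lemma}
\proof
Let $m=m(u)=u'uu''$. Choose $x\in M(u)$, and let $v$ be the unit vector orthogonal to $\ker\alpha$ with $\alpha(v)>0$. For a generic $g$, consider the three lines
\[l_0(t)=j_g(x+tv),\qquad l_1(t)=j_{gu'}(x+tv),\qquad l_2(t)=j_{gu'u}(x+tv).\]
We have $j_{gu'uu''}=j_g\circ\nu(m)$ and $\nu(m)(x+tv)=x-tv$. So by Lemma~\ref{lem:charts} there are numbers $\varepsilon=e(u)/\alpha(v)$, $\varepsilon'$ and $\varepsilon''$ with
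\[l_0(t)=l_1(t)\ \ (t\leq-\varepsilon'),\qquad l_1(t)=l_2(t)\ \ (t\geq\varepsilon),\qquad l_2(t)=l_0(-t)\ \ (t\leq-\varepsilon''),\]
and the lines have no other intersections. A point on all three lines satisfies $l_0(t)=l_0(-t)$, so it has parameter $t=0$.

Suppose that one of the sums $\varepsilon+\varepsilon'$, $\varepsilon+\varepsilon''$, $\varepsilon'+\varepsilon''$ is at most zero. The three lines then share the segment between the two corresponding branch points. This segment must be the point with parameter $0$. So two of the three numbers vanish and the third is at most zero. Applying the same argument to another sum gives $\varepsilon=\varepsilon'=\varepsilon''=0$.

Otherwise the three branch points are the corners of a geodesic triangle, and the three sums are its side lengths. The triangle inequality gives $\varepsilon\geq0$. At each corner the two sides are the outward normals of two adjacent flats, so the angle there is at least the minimal angle. The angles of a triangle in a CAT(0)-space add up to at most $\pi$. So this case cannot occur if the minimal angle exceeds $\pi/3$. \qed

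\subsection{Small angles}

In this subsection the root system of $G_1$ is not of type $\mathsf{B}_n$, $\mathsf{C}_n$ or $\mathsf{BC}_n$. It is therefore reduced, and every root makes an angle $2\pi/3$ with one of its $W$-conjugates. We show that the defect vanishes whatever the minimal angle is.

Let $Y$ be the space of sections at finite $L^2$-distance from $J(0)$. It is a complete CAT(0)-space (see \cite{Mon}). By Lemma~\ref{lem:charts}, the group $A$ and the root groups act on it, and $J(\A)$ is a flat on which $A$ acts through $\nu$. Put
\[Y_\alpha=\{y\in Y:d(y,ay)=|\nu(a)|\text{ for all }a\in A_\alpha\}.\]
This closed convex set contains $J(\A)$ and is invariant under $A$ and $U_\alpha$. By the flat torus theorem \cite[II.7.1]{BH} it splits as $\ker\alpha\times T_\alpha$. Each $u\in U_\alpha$ acts on the first factor by a translation, which is trivial because $u$ has fixed points in $J(\A)$.

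\begin{lemma}\label{lem:meet}
If $\alpha$ and $\beta$ are not proportional, then $Y_\alpha\cap Y_\beta=J(\A)$.
\end{lemma}
\proof
Let $y$ lie in the intersection. The group $A^0=A_\alpha A_\beta$ has finite index in $A$. By the flat torus theorem, $d(y,a^ny)=n|\nu(a)|$ for $a\in A^0$ and $n\geq1$. Equality in Minkowski's inequality, together with (L2), shows that the points $y(ga^n)$ are spaced at distance $|\nu(a)|$ along a geodesic line. By \eqref{eq:close} its ends are given by $c_g(\pm\nu(a))$.

So $y(g)$ minimizes $b_{c_g(v)}+b_{c_g(-v)}$ for a dense set of unit vectors $v$. Hence it minimizes $f_g$, and we can write $y(g)=j_g(z(g))$. Since $y(ga)=j_g(z(g)+\nu(a))$, the function $z$ is $A^0$-invariant. By (L2) it is constant. \qed

\begin{lemma}\label{lem:small}
The defect vanishes identically.
\end{lemma}
\proof
By Lemma~\ref{lem:open}, all $u\in U_\alpha$ with $\omega(u)$ large enough fix $J(0)$. Conjugating by $A$, we see that the defects are bounded above. Let $w$ be their supremum over all roots, and suppose that $w>0$. Note that $U_{\delta,x,w}$ fixes $J(x)$ for every root $\delta$.

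Choose $u\in U_\alpha$ with $e(u)>w/2$. Let $\tilde u\in U_\beta$ be an $N$-conjugate of $u$, where $\beta$ makes an angle $2\pi/3$ with $\alpha$. Choose $x\in\A$ with
\[\alpha(x)+\omega(u)=\beta(x)+\omega(\tilde u)=w/2.\]
Neither $u$ nor $\tilde u$ fixes $J(x)$. Let $y$ be the projection of $J(x)$ onto $\Fix(u)$, and let $y'$ be the projection of $y$ onto $Y_\beta$. We will compare the displacements of $\tilde u$ at $J(x)$, $y$ and $y'$.

Let $K$ be generated by the groups $U_{p\alpha+q\beta,\,x,\,w}$ with $p,q\geq1$. It fixes $J(x)$. By (B2) it is normalized by $u$ and $\tilde u$, and it contains their commutator. So $u$ and $\tilde u$ act as commuting isometries on $\Fix(K)$. By (P2), $y$ is the projection of $J(x)$ onto the $\tilde u$-invariant set $\Fix(K)\cap\Fix(u)$. Applying (P1) twice, we obtain
\begin{equation}\label{eq:decrease}
d(y',\tilde uy')\leq d(y,\tilde uy)\leq d(J(x),\tilde uJ(x)).
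\end{equation}

Next we locate $y'$. By (P2) we have $y\in Y_\alpha$. By (P1), applied to $A_\alpha$, also $y'\in Y_\alpha$. So $y'=J(x')$ by Lemma~\ref{lem:meet}, and $y'$ is the point of $J(\A)$ nearest to $y$. The splitting of $Y_\alpha$ shows that $x'=x+t_0v$ for some $t_0\in\R$, where $v$ is the unit normal of $\ker\alpha$ with $\alpha(v)>0$.

We claim that $t_0>0$. Put $q_t=J(x+tv)$, let $y_t$ be its projection onto $\Fix(u)$, and put $\Delta(t)=d(q_t,y_t)^2$. The CAT(0) inequality for the quadrilateral $q_0,q_t,y_t,y$ reads
\[d(q_t,y)^2+d(q_0,y_t)^2\leq\Delta(0)+\Delta(t)+t^2+d(y,y_t)^2.\]
Since $y$ is a projection, $d(q_0,y_t)^2\geq\Delta(0)+d(y,y_t)^2$. Hence $d(q_t,y)^2\leq\Delta(t)+t^2$. The function $\Delta$ is convex, positive at $0$ and zero for large $t$, so its right derivative at $0$ is negative. Therefore $d(q_t,y)<d(q_0,y)$ for small $t>0$. As $t\mapsto d(q_t,y)$ is convex, the claim follows.

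Since $\beta(v)<0$, we get $\beta(x')<\beta(x)$. The function $z\mapsto d(J(z),\tilde uJ(z))$ is convex on $\A$ and vanishes exactly on $D(\tilde u)$. So it depends only on $\beta(z)$, and it is strictly decreasing in $\beta(z)$ where it is positive. Thus it is larger at $x'$ than at $x$, contrary to \eqref{eq:decrease}. Hence $w\leq0$, and Lemma~\ref{lem:triangle} completes the proof. \qed

\subsection{Constructing the embedding}

Under either alternative in (b), the defect is zero. So $J(x)$ is fixed by the groups $U_{\alpha,x,0}$, as well as by the stabilizer of $x$ in $N$ and by $G'$. By (B1) and Lemma~\ref{lem:charts}(i), the map $J$ extends to a $G$-equivariant map from the building $\cI$ of $G_1$ to the set of sections.

For each $z\in\cI$, the section $J(z)$ is fixed by an open subgroup of $G$. So it has a unique locally constant representative, and identities between such representatives hold for all $g$. Define $\Phi(z)=J(z)(1)$. For $\gamma\in\Gamma$ we have
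\[\Phi(\gamma z)=(\gamma J(z))(1)=J(z)(\gamma)=\gamma\Phi(z).\]
Any two points of $\cI$ have the form $hx,hx'$ with $h\in G_1$ and $x,x'\in\A$. The equality $d(j_{gh}(x),j_{gh}(x'))=|x-x'|$ holds for almost all $g$, hence for $g=1$. So $\Phi$ is an isometric embedding for the rescaled metric of $\cI$.

For uniqueness, let $\Phi'$ be an equivariant homothetic embedding of the building of some $G_i$. We may enlarge the separable subspace so that it contains the image. For a point $o$ of the standard apartment, $g\mapsto\Phi'(go)$ is a section. By \eqref{eq:close} it has the same velocities as $\varphi$. Hence $i=1$, and $\Phi'(g\A)$ has the same boundary as $F(g)$. So $\Phi'(g\A)=F(g)=\Phi(g\A)$ for almost every $g$. Each point of $\cI$ lies in $g\A$ for an open set of $g$, so the two images coincide. This proves case (b).

\subsection{Fixed points at infinity}\label{s:casea}

By Lemma~\ref{lem:pi} and case (b), case (a) follows from the next lemma. The rescaling in its proof goes back to Shalom \cite{Sha}; compare \cite{IK}.

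\begin{lemma}
Let $\Gamma$ act on a complete CAT(0)-space $X$ of dimension $n\leq r$. If $n<r$, or if $\Gamma$ fixes a point of $\partial X$, then $\Gamma$ fixes a point of $X$.
\end{lemma}
\proof
We use induction on $n$; the case $n=0$ is trivial. Suppose there is no fixed point in $X$. If there is none in $\partial X$ either, then $n\geq r$ by Lemma~\ref{lem:sphere}, contrary to the hypothesis. So $\Gamma$ fixes some $\xi\in\partial X$.

Put $\delta(x)=\max_{\gamma\in S}d(x,\gamma x)$. For each $j$ there is a point $x_j$ such that $\delta\geq\delta(x_j)/2$ on the ball of radius $j\delta(x_j)$ around $x_j$. Indeed, otherwise we could halve $\delta$ repeatedly along a Cauchy sequence, whose limit would be fixed. Let $X_1$ be an ultralimit of the spaces $(X,d/\delta(x_j))$, based at $x_j$. Then $\Gamma$ acts on $X_1$ with $\delta\geq1/2$ everywhere. The rays from $x_j$ to $\xi$ give a ray $c$ in $X_1$, along which every displacement function is nonincreasing.

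Let $X_2$ be an ultralimit of $X_1$ based at the points $c(j)$. Again $\Gamma$ acts with $\delta\geq1/2$, and $\dim X_2\leq n$. The ray $c$ gives a line in $X_2$, which each element of $\Gamma$ maps to a parallel line with the same orientation. So $\Gamma$ preserves its parallel set $\R\times X_3$ and acts on $\R$ by translations. These are trivial by (L1). As $\dim X_3\leq n-1<r$, the induction hypothesis gives a fixed point in $X_3$. This contradicts $\delta\geq1/2$. \qed

This completes the proof of the main result.

\section{Spaces of dimension greater than the rank}\label{s:examples}

\paragraph{The bound in (a).}
Let $s=1$, let $k_1$ be non-archimedean, and let $\cI$ be the building. The warped product $\R\times_{e^t}\cI$ is a complete CAT($-1$)-space of dimension $r+1$; see \cite{AB}. The group $\Gamma$ acts on it without a fixed point, and there is no $2$-flat, hence no copy of $\cI$. So $r$ cannot be replaced by $r+1$ in (a). This action fixes a point at infinity, which shows that the hypothesis on $\partial X$ in (b) is needed.

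\paragraph{Complexes whose flats branch.}
The next lemma puts no bound on the dimension of the cells.

\begin{lemma}\label{lem:complex}
Let $X$ be a locally finite, piecewise Euclidean CAT(0)-complex with cocompact automorphism group. Suppose that every $r$-flat lies in the $r$-skeleton. Then $X$ has telescopic dimension at most $r$, and its $r$-flats branch.
\end{lemma}
\proof
A convex subset isometric to $\R^r\times[0,\varepsilon]$ with $\varepsilon>0$ is a union of $r$-flats. It would lie in the $r$-skeleton, so no such subset exists. In particular there is no $(r+1)$-flat, and the first claim follows from \cite[Thm.~C]{Kle}.

Let $F$ and $F'$ be adjacent, and let $\varepsilon$ be the limit of the distance from $F$ to $F'$ in the direction of the common hemisphere. If $\varepsilon>0$, translating back by automorphisms and passing to a limit gives a subset $\R^r\times[0,\varepsilon]$. So $\varepsilon=0$. By invariance of domain, $F$ is a union of $r$-cells. The barycenter of an $r$-cell has distance from the other cells of the $r$-skeleton bounded below, uniformly in the cell. Hence $F'$ meets every $r$-cell of $F$ which lies far enough in that direction. \qed

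\begin{remark}\label{rem:open}\rm
We do not know whether every action of a non-archimedean lattice of higher rank, without fixed points in $X\cup\partial X$, contains the building. Beyond the critical dimension our method meets two obstacles. The flats $F(g)$ need not exist or be unique, and adjacent flats may approach each other without meeting.
\end{remark}

\section{Actions of certain arithmetic groups}

Let $n\geq3$ and $m\geq2$. The group $\SL_n(\Z[1/m])$ is an irreducible lattice in $\SL_n(\R)\times\prod_{p\mid m}\SL_n(\mathbb{Q}_p)$, and all factors have rank $n-1$. The main result therefore classifies the actions which are extremal for Farb's theorem.

\begin{cor}
Let $\SL_n(\Z[1/m])$ act without a fixed point on a complete CAT(0)-space $X$ of dimension at most $n-1$. Then there is a unique prime $p\mid m$ such that $X$ contains an invariant convex subset equivariantly homothetic to the building of $\SL_n(\mathbb{Q}_p)$.
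\end{cor}

By Lemma~\ref{lem:complex}, the same conclusion holds for the complexes described there, with $r=n-1$ and in any dimension, provided that no point at infinity is fixed.

Finally we consider a single non-archimedean factor. This covers $\SL_n(\mathbb{F}_q[t])$ for $n\geq3$, and the cocompact lattices of higher rank $p$-adic groups, including those of exceptional type.

\begin{cor}
Let $s=1$, let $k_1$ be non-archimedean, and let $\Gamma$ act without a fixed point on a complete CAT(0)-space $X$ of dimension at most $r$. Then the orbit maps are quasi-isometric embeddings, every element of $\Gamma$ is semisimple, and the translation lengths are a fixed multiple of those on the building. If $X$ has no proper nonempty invariant closed convex subset, then it is equivariantly homothetic to the building.
\end{cor}
\proof
The first claim follows from the main result and (L3). The next two follow from (P1), applied to the projection onto the embedded building. The last one is immediate. \qed

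\end{document}
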